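\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate,mathtools}
\usepackage[T1]{fontenc}
\usepackage[margin=24truemm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainthm}{Main Theorem}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}_2}
\newcommand{\kk}{\boldsymbol{k}}
\newcommand{\bl}{\boldsymbol{l}}
\newcommand{\qmzv}{\mathsf{qMZV}}
\newcommand{\ser}{\langle\!\langle z\rangle\!\rangle}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Fil}{Fil}

\title{Okounkov's spanning conjecture for multiple $q$-zeta values}
\author{Claude}
\date{Autonomous unpublished manuscript}

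\begin{document}

\begin{abstract}
We prove Okounkov's conjecture that his algebra of multiple $q$-zeta values is spanned by the values with entries $2$, $3$, $4$ and $5$. In the Bradley--Zhao normalization, only odd denominators are needed. It follows that multiple Eisenstein series are also spanned by those with entries at most five, in analogy with Brown's theorem on Hoffman's conjecture. By refactorizing a noncommutative infinite product, we obtain a family of relations with integer coefficients. Modulo two, these relations give a fixed point equation, whose solutions are determined by their coefficients on the first four letters.
\end{abstract}

\maketitle

\section{Introduction}

This paper proves the $q$-analogue of Hoffman's conjecture proposed by Okounkov \cite{O}. An \emph{index} is a possibly empty tuple $\kk=(k_1,\ldots,k_r)$ of integers $k_i\geq2$, and its weight is $|\kk|=k_1+\cdots+k_r$. In his study of Hilbert schemes of points, Okounkov introduced the series
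\[
 Z(\kk)=\sum_{n_1>\cdots>n_r>0}\prod_{i=1}^r\varphi_{k_i}(q^{n_i}),
 \qquad
 \varphi_k(t)=\frac1{(1-t)^k}\cdot
 \begin{cases}t^{k/2},&k\text{ even},\\ t^{(k-1)/2}(1+t),&k\text{ odd},\end{cases}
\]
with $Z(\varnothing)=1$. They span a $\QQ$-algebra $\qmzv\subset\QQ[[q]]$. Let $\Fil_n$ be the span of those of weight at most $n$, and put $d_n=\dim\Fil_n/\Fil_{n-1}$. Conjecture~1 of \cite{O} asserts that $\qmzv$ is spanned by the $Z(\kk)$ with $2\leq k_i\leq5$. It also asserts that $\qmzv$ is $\ZZ/2$-graded and stable under $q\,d/dq$, and that
\begin{equation}\label{eq:dimension}
 \sum_{n\geq0}d_nX^n\overset{?}{=}\frac1{1-X^2-X^3-X^4-X^5+X^8+X^9+X^{10}+X^{11}+X^{12}}\,.
\end{equation}

The stability under the derivative was proved by Bachmann, Kanno and Maesaka \cite{BKM}. Bachmann and Kanno \cite{BK} identified $\Fil_n/\Fil_{n-1}$ with the $\QQ$-span $\mathcal E_n$ of the multiple Eisenstein series of weight $n$. These series go back to Gangl, Kaneko and Zagier \cite{GKZ}. For $\tau$ in the upper half-plane, they are
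\[
 G(\kk)=\lim_{M\to\infty}\lim_{N\to\infty}
 \sum_{\substack{(m_1,n_1)>\cdots>(m_r,n_r)>(0,0)\\ |m_i|<M,\ |n_i|<N}}\ \prod_{i=1}^r\frac1{(m_i\tau+n_i)^{k_i}}\,,
\]
where pairs of integers are ordered lexicographically.

For multiple zeta values, Hoffman \cite{Ho} conjectured that the entries $2$ and $3$ suffice, and Brown \cite{Br} proved this by motivic methods. Hirose \cite{Hi2} recently gave an algebraic proof, which shows that the denominators can be taken odd. Relations among multiple zeta values need not lift to $q$-series. For example, $3\zeta(4)=4\zeta(2,2)$, whereas $G(4)$ and $G(2,2)$ are linearly independent. To our knowledge, it was not known that $\qmzv$ is spanned by values with bounded entries, for any bound.

To state the result integrally, we use the normalization of Bradley \cite{Bra} and Zhao \cite{Zh},
\[
 \zeta_q(\kk)=\sum_{n_1>\cdots>n_r>0}\prod_{i=1}^rf_{k_i}(q^{n_i}),
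 \qquad f_k(t)=\frac{t^{k-1}}{(1-t)^k}\,.
\]
Let $\ZZ_{(2)}$ be the ring of rational numbers with odd denominator. Call an index \emph{reduced} if its entries lie in $\{2,3,4,5\}$ and it has no string of consecutive entries of the form
\[
 (4,\underbrace{2,\ldots,2}_{a},3,2)\qquad\text{or}\qquad(4,\underbrace{2,\ldots,2}_{a},3,3)\qquad(a\geq0)\,.
\]

\begin{mainthm}
Every $\zeta_q(\kk)$ is a $\ZZ_{(2)}$-linear combination of the $\zeta_q(\bl)$ with $\bl$ reduced and $|\bl|\leq|\kk|$. In particular, $\Fil_n$ is spanned by the $Z(\bl)$ of weight at most $n$ with entries in $\{2,3,4,5\}$.
\end{mainthm}

\begin{cor}\label{cor:main}
\begin{enumerate}[\upshape(i)]
\item Every $G(\kk)$ is a $\ZZ_{(2)}$-linear combination of the $G(\bl)$ with $\bl$ reduced and $|\bl|=|\kk|$.
\item The dimension $d_n$ is at most the coefficient of $X^n$ in
\[
 \frac1{1-X^2-X^3-X^4-X^5+X^9/(1-X)}\,.
\]
\item The parity of $|\kk|$ in $Z(\kk)$ defines a $\ZZ/2$-grading of the algebra $\qmzv$. Each of the two parts is spanned by the $Z(\bl)$ of that parity with entries in $\{2,3,4,5\}$.
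\end{enumerate}
\end{cor}

The grading in (iii) is a quick consequence of \cite{BK}. Together with \cite{BKM}, these results give all assertions of Okounkov's Conjecture~1 except \eqref{eq:dimension}, which we do not prove. In particular, we do not claim that the reduced indices give a basis.

The idea of the proof can be seen in weight six. In Proposition~\ref{prop:reflection}, we obtain an identity of series in noncommuting letters $z_2,z_3,\ldots$, with one relation for each word. Modulo lower weights, the word $z_4z_2$ gives
\[
 \zeta_q(4,2)\equiv4\zeta_q(3)^2-5\zeta_q(6)-2\zeta_q(4,2)-2\zeta_q(3,3)\,.
\]
The product has an even coefficient, and modulo two the relation replaces $\zeta_q(6)$ by $\zeta_q(4,2)$. The products of top weight have even coefficients in general. What remains is a linear fixed point equation involving operators $R_2,R_3,\ldots$ on the free algebra over $\FF$, see Theorem~\ref{thm:fixed}. Two conservation laws bring every product of these operators into a normal form. We then show that the normal forms are distinguished by reduced words.

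Our relations come from a recursion in an auxiliary parameter, as do the confluence relations of \cite{HS,Hi1} and the relations of \cite{HMW}. The recursion is a refactorization, a standard device for discrete integrable systems and isomonodromy transformations \cite{MV,Bo}. We apply it to a product $L(t)L(1/t)^{-1}$ of the kind used in Sklyanin's work on the reflection equation \cite{Sk}. The symmetry of this product is what keeps entries smaller than two out of the relations. The use of the prime two follows \cite{Br,Hi2}. A fixed point equation modulo two, with different operators, is also the main step in Willwacher's account \cite{W} of OpenAI's proof of the Deligne--Drinfeld conjecture. The proof of the Main Theorem does not depend on results from these papers.

\section{The reflection identity}\label{sec:reflection}

In this section, we construct the relations and reduce them modulo two. Put $y=t/(1-t)$, so that $f_k(t)=y^{k-1}(1+y)$. Then $f_2,\ldots,f_n$ form a $\ZZ$-basis of
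\begin{equation}\label{eq:lattice}
 \{P\in\ZZ[y]\mid\deg P\leq n,\ P(0)=P(-1)=0\}\,.
\end{equation}
The inversion $t\mapsto1/t$ acts by $y\mapsto-1-y$ and preserves this group. Let $\mathcal Z_n$ be the $\ZZ_{(2)}$-span of the $\zeta_q(\kk)$ with $|\kk|\leq n$. By \eqref{eq:lattice}, the product $f_if_j$ is an integer combination of $f_2,\ldots,f_{i+j}$. Multiplying nested sums therefore gives
\begin{equation}\label{eq:product}
 \mathcal Z_m\mathcal Z_n\subset\mathcal Z_{m+n}\,.
\end{equation}

Let $p$ be a second variable and put $\tilde t=1/(pt)$. The values $\tilde y$ and $w$ of the function $y$ at $\tilde t$ and $1/p$ satisfy $y\tilde y=w(1+y+\tilde y)$. Accordingly, we work over
\[
 K=\ZZ[w,y,\tilde y]/\bigl(y\tilde y-w(1+y+\tilde y)\bigr)\,.
\]
A polynomial in $y$ is evaluated at $\tilde t$, $1/p$ or $p$ by replacing $y$ with $\tilde y$, $w$ or $-1-w$. The ring $K$ is a free $\ZZ[w]$-module with basis
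\begin{equation}\label{eq:basis}
 1,\quad y,y^2,\ldots,\quad\tilde y,\tilde y^2,\ldots,
\end{equation}
and rewriting a polynomial in this basis does not increase its total degree in $w,y,\tilde y$.

For a commutative ring $C$, let $C\ser$ be the ring of formal series over $C$ in noncommuting letters $z_2,z_3,\ldots$. The word $z_{\kk}=z_{k_1}\cdots z_{k_r}$ has weight $|\kk|$, and we use the same notation for other products indexed by $\kk$. We call a series \emph{unital} if its part of weight zero is $1$. We call a series over $K$ \emph{bounded} if, for every $n$, its coefficients in weight $n$ have total degree at most $n$. The bounded unital series form a group. Put
\[
 L(t)=1+\sum_{k\geq2}z_kf_k(t)\,.
\]

\begin{lem}\label{lem:factor}
There is a bounded unital series $L^\flat(t)=1+\sum_{k\geq2}z_k^\flat f_k(t)$ with $z_k^\flat\in\ZZ[w]\ser$ such that
\begin{equation}\label{eq:factor}
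 L(t)L(\tilde t)^{-1}=L^\flat(\tilde t)^{-1}L^\flat(t)\,,
\end{equation}
and such that $z_k^\flat=z_k$ at $w=0$ and at $w=-1$.
\end{lem}

\begin{proof}
Put $M=L(t)L(\tilde t)^{-1}$. Consider the equation $YM=X$ for unital series $X$ over $\ZZ[w,y]$ and $Y$ over $\ZZ[w,\tilde y]$. Its part of weight $n$ is
\[
 X_n-Y_n=\sum_{j<n}Y_jM_{n-j}\,.
\]
By \eqref{eq:basis} and induction on $n$, there is a unique solution with $X|_{y=0}=1$, and it is bounded. Every other solution is therefore $(cX,cY)$ for a unital $c\in\ZZ[w]\ser$.

Let $\sigma$ be the involution of $K$ which exchanges $y$ and $\tilde y$ and fixes $w$. Since $\sigma M=M^{-1}$, we have $(\sigma X)M=\sigma Y$. Thus $\sigma Y=cX$ and $\sigma X=cY$ for some $c$ as above. Applying $\sigma$ to the second equation gives $X=c^2X$, so $c^2=1$. If $c_n$ were the first nonzero part of $c-1$, we would have $2c_n=0$. Hence $c=1$ and $Y=\sigma X$.

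The substitution $(y,\tilde y)=(0,-1)$ is defined on $K$ and sends $M$ to $1$. Applying it to $YM=X$ gives $X|_{y=-1}=X|_{y=0}=1$. By \eqref{eq:lattice}, the series $L^\flat(t)=X$ has the required form.

Finally, the uniqueness argument remains valid after putting $w=0$ or $w=-1$. The relation in $K$ then becomes $y\tilde y=0$ or $(1+y)(1+\tilde y)=0$. In both cases $f_i(t)f_j(\tilde t)=0$ for all $i,j\geq2$, so $L(t)$ and $L(\tilde t)$ commute. The normalized solution is then $(L(t),L(\tilde t))$.
\end{proof}

By boundedness, the part of weight $n$ of $z_k^\flat$ has degree at most $n-k$ in $w$, and it vanishes for $n<k$. Hence the substitution $z_k\mapsto z_k^\flat$ defines a ring homomorphism $F\mapsto F^\flat$ on series. Define a linear operator by
\[
 \mathcal R(p)F=F^\flat\,L^\flat(1/p)\,.
\]
If $F$ is a word of weight $m$, the coefficients of $\mathcal R(p)F-F$ in weight $n$ are polynomials in $w$ of degree at most $n-m$ which vanish at $0$ and $-1$. By \eqref{eq:lattice}, we can write
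\begin{equation}\label{eq:R-expansion}
 \mathcal R(p)=\id+\sum_{k\geq2}f_k(p)\mathcal R_k\,,
\end{equation}
where $\mathcal R_k$ is an operator on $\ZZ\ser$ which raises weights by at least $k$. In the same way,
\[
 L(t)L(1/t)^{-1}=1+\sum_{k\geq2}a_kf_k(t)\,,
\]
where $a_k\in\ZZ\ser$ has no terms of weight less than $k$. Its part of weight $k$ is the coefficient of $y^k$ in $(1+\sum_jz_jy^j)(1+\sum_jz_j(-y)^j)^{-1}$. Therefore
\begin{equation}\label{eq:even}
 \text{the part of weight $k$ of $a_k$ is divisible by $2$.}
\end{equation}

\begin{prop}\label{prop:reflection}
In $\ZZ[[q]]\ser$, we have
\begin{equation}\label{eq:reflection}
 \sum_{\kk}\zeta_q(\kk)z_{\kk}=\sum_{\kk,\bl}\zeta_q(\kk)\zeta_q(\bl)\,\mathcal R_{\kk}(a_{\bl})\,.
\end{equation}
\end{prop}

\begin{proof}
In the following products, factors with larger $n$ stand further to the left. They converge $q$-adically because $f_k(q^{\pm n})\in q^n\ZZ[[q]]$ for $n\geq1$. For $N\geq0$, put
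\[
 \Pi_N=\prod_{n\geq1}L(q^n)L(q^{-n-N})^{-1}\,.
\]
Then $\Pi_0=\sum_{\bl}\zeta_q(\bl)a_{\bl}$, and $\Pi_N$ tends to the left side of \eqref{eq:reflection} as $N\to\infty$. For $N\geq1$, apply \eqref{eq:factor} with $p=q^N$ and $t=q^n$ to each factor, and regroup. This gives
\begin{align*}
 \Pi_N&=\cdots L^\flat(q^{-2-N})^{-1}L^\flat(q^2)\,L^\flat(q^{-1-N})^{-1}L^\flat(q)\\
 &=\Bigl(\prod_{n\geq1}L^\flat(q^n)L^\flat(q^{-n-N+1})^{-1}\Bigr)L^\flat(q^{-N})
 =\mathcal R(q^N)\Pi_{N-1}\,.
\end{align*}
Hence $\Pi_N=\mathcal R(q^N)\cdots\mathcal R(q)\Pi_0$. By \eqref{eq:R-expansion}, this product of operators tends to $\sum_{\kk}\zeta_q(\kk)\mathcal R_{\kk}$.
\end{proof}

We now pass to leading terms. Given a bounded series, keep only the terms of total degree $n$ in each weight $n$, reduce modulo two, and substitute
\[
 y=\frac1x\,,\qquad\tilde y=\frac1{x+u}\,,\qquad w=\frac1u\,.
\]
This substitution kills the leading part $y\tilde y-w(y+\tilde y)$ of the relation in $K$. We thus obtain a ring homomorphism from bounded series to $\FF(x,u)\ser$. The images of $L(t)$ and $L^\flat(t)$ have the form
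\[
 \Lambda(x)=1+\sum_{k\geq2}z_kx^{-k},\qquad\Lambda'(x)=1+\sum_{k\geq2}z_k'x^{-k}\,,
\]
and \eqref{eq:factor} becomes
\begin{equation}\label{eq:factor-two}
 \Lambda'(x+u)\Lambda(x)=\Lambda'(x)\Lambda(x+u)\,.
\end{equation}
Let $B=\FF\langle z_2,z_3,\ldots\rangle$, and let $B_n$ be its part of weight $n$. Since $z_k^\flat-z_k$ is divisible by $w(1+w)$, we have
\begin{equation}\label{eq:order-two}
 z_k'=z_k+\sum_{j\geq2}c_{k,j}u^{-j}\qquad\text{with }c_{k,j}\in B_{k+j}\,.
\end{equation}
Write $F\mapsto F'$ for the $\FF(x,u)$-algebra homomorphism given by $z_k\mapsto z_k'$. Let $R_k\colon B\to B$ be the reduction modulo two of the part of $\mathcal R_k$ which raises weights by exactly $k$. Taking leading terms in \eqref{eq:R-expansion} gives
\begin{equation}\label{eq:R-two}
 F+\sum_{k\geq2}R_k(F)u^{-k}=F'\Lambda'(u)\qquad(F\in B)\,.
\end{equation}

\begin{thm}\label{thm:fixed}
Let $n\geq1$, and let $\ell\colon\mathcal Z_n\to\FF$ be a $\ZZ_{(2)}$-linear map which vanishes on $\mathcal Z_{n-1}$. Then
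\[
 \sum_{|\kk|=n}\ell(\zeta_q(\kk))\,z_{\kk}=\sum_{|\kk|=n}\ell(\zeta_q(\kk))\,R_{\kk}(1)\,.
\]
\end{thm}

\begin{proof}
Only pairs with $|\kk|+|\bl|\leq n$ contribute to the part of weight $n$ of \eqref{eq:reflection}. By \eqref{eq:product}, we may apply $\ell$ to this part, and the pairs with $|\kk|+|\bl|<n$ give zero. By \eqref{eq:even}, so do the pairs with $|\kk|+|\bl|=n$ and $\bl\neq\varnothing$. The remaining pairs give the right side.
\end{proof}

\section{The operators modulo two}\label{sec:operators}

In this section, we find a normal form for products of the $R_k$. All computations take place in characteristic two. The coefficient of each word is a rational function of $x$ and $u$, and we expand these coefficients one word at a time. Put
\[
 D=1+z_2u^{-2}+z_3u^{-3},\qquad D^{-1}=\sum_{j\geq0}h_ju^{-j}\,.
\]
Thus $h_j$ is the sum of all words of weight $j$ in $z_2$ and $z_3$, and $h_j\neq0$ for $j\neq1$.

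\begin{lem}\label{lem:conserved}
We have $D'=D$ and $z_5'+u^3z_2'D=z_5+u^3Dz_2$.
\end{lem}

\begin{proof}
Put $\Delta=\Lambda(x+u)+\Lambda(x)$. Then \eqref{eq:factor-two} is equivalent to $\Delta'\Lambda(x)=\Lambda'(x)\Delta$. At $x=\infty$, we have
\[
 (x+u)^{-k}+x^{-k}=O(x^{-7})+
 \begin{cases}
  u^2x^{-4}+u^4x^{-6},&k=2,\\
  ux^{-4},&k=3,\\
  ux^{-6},&k=5,\\
  0,&k=4\text{ or }k\geq6.
 \end{cases}
\]
Hence $\Delta=u^4(D+1)x^{-4}+(u^4z_2+uz_5)x^{-6}+O(x^{-7})$. Comparing the coefficients of $x^{-4}$ gives $D'=D$. The coefficients of $x^{-6}$ then give
\[
 u^4z_2'+uz_5'+u^4(D+1)z_2=u^4z_2+uz_5+u^4z_2'(D+1)\,,
\]
which is the second assertion.
\end{proof}

It is convenient to remove the factor $D$. Put $F^*=D^{-1}F'D$ and $E=D^{-1}\Lambda'(u)$, and define operators $T_k\colon B_n\to B_{n+k}$ by
\[
 T(u)F=F^*E=\sum_{k\geq0}T_k(F)u^{-k}\,.
\]
Write $\lambda(F)$ for left multiplication by $F$, and put $\lambda_i=\lambda(z_i)$. With $T_{-1}=0$, equation \eqref{eq:R-two} says that
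\begin{equation}\label{eq:R-T}
 R_k=T_k+\lambda_2T_{k-2}+\lambda_3T_{k-3}\qquad(k\geq2)\,.
\end{equation}
The second identity of Lemma~\ref{lem:conserved} gives the case $i=2$ of
\begin{equation}\label{eq:two-three}
 z_i^*=z_i+u^{i-5}\bigl(D^{-1}z_5+z_5^*D^{-1}\bigr)\qquad(i=2,3)\,,
\end{equation}
and the case $i=3$ follows from $D^*=D$.

\begin{lem}\label{lem:low}
We have $T_0=\id$, $T_1=T_2=T_3=0$ and $T_5=\lambda_5$.
\end{lem}

\begin{proof}
Expand all coefficients in $\FF[x^{\pm1}][[u^{-1}]]$ and compute modulo $u^{-6}$. The binomial theorem gives $\Lambda(x+u)\equiv DU$, where
\[
 U=1+Hu^{-4}+z_5u^{-5},\qquad H=z_4+xz_3+x^2z_2\,.
\]
By $D'=D$ and \eqref{eq:order-two}, we also have $\Lambda'(x+u)\equiv DU$. Setting $x=0$ gives $E\equiv1+z_4u^{-4}+z_5u^{-5}$. Moreover, \eqref{eq:factor-two} gives
\[
 \Lambda(x)^*\equiv U\Lambda(x)U^{-1}\equiv\Lambda(x)+[H,\Lambda(x)]u^{-4}+[z_5,\Lambda(x)]u^{-5}\,.
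\]
Let $\partial$ be the derivation of $B$ which sends $z_k$ to the coefficient of $x^{-k}$ in $[H,\Lambda(x)]$. Then $F^*\equiv F+\partial(F)u^{-4}+[z_5,F]u^{-5}$ holds for the letters, and hence for all $F\in B$. Multiplying by $E$ gives
\[
 T(u)F\equiv F+\bigl(\partial(F)+Fz_4\bigr)u^{-4}+z_5Fu^{-5}\,.\qedhere
\]
\end{proof}

Put $W=\{4,6,7,8,\ldots\}$. A \emph{monomial} is a word in the symbols $\lambda_2$, $\lambda_3$, $\lambda_5$ and $T_k$ with $k\in W$. It acts on $B$ by composition, and its weight is the sum of its subscripts. We call it \emph{normal} if no $T_k$ is directly followed by $\lambda_2$ or $\lambda_3$.

\begin{prop}\label{prop:normal}
Every operator $R_{\kk}$ is a sum of normal monomials.
\end{prop}

\begin{proof}
By \eqref{eq:R-T} and Lemma~\ref{lem:low}, it is a sum of monomials. We have $T(u)\lambda(F)=\lambda(F^*)T(u)$, so \eqref{eq:two-three} and $D^*=D$ give
\[
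 T(u)\lambda_i=\lambda_iT(u)+u^{i-5}\bigl(\lambda(D^{-1}z_5)T(u)+T(u)\lambda(z_5D^{-1})\bigr)\qquad(i=2,3)\,.
\]
The coefficient of $u^{-k}$ is
\[
 T_k\lambda_i=\lambda_iT_k+\sum_{a+b=k+i-5}\bigl(\lambda(h_a)\lambda_5T_b+T_b\lambda_5\lambda(h_a)\bigr)\,.
\]
By Lemma~\ref{lem:low}, the last sum is a sum of monomials, each containing $\lambda_5$. Thus replacing $T_k\lambda_i$ by $\lambda_iT_k$ changes a monomial only by monomials of the same weight with more symbols $\lambda_5$. Finitely many such replacements make the monomial normal. The number of symbols $\lambda_5$ is bounded in each weight, so the claim follows by descending induction on this number.
\end{proof}

We also need the action of $T(u)$ on words with small letters. Let $I_m$ be the ideal of series in which every word contains a letter $z_k$ with $k>m$.

\begin{lem}\label{lem:quotient}
The map $F\mapsto F^*$ preserves $I_4$ and $I_5$. We have
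\begin{align}
 z_i^*&\equiv z_i\quad(i=2,3,4),\qquad E\equiv1+z_4D^{-1}u^{-4}&&\pmod{I_4},\label{eq:mod-four}\\
 z_5^*&\equiv E\,z_5\,\Lambda(u)^{-1}D&&\pmod{I_5}.\label{eq:mod-five}
\end{align}
\end{lem}

\begin{proof}
Let $m\in\{4,5\}$. In $\Lambda'(x)=\Lambda'(x+u)\Lambda(x)\Lambda(x+u)^{-1}$, the outer factors are regular at $x=0$. Modulo $I_m$, the middle factor has a pole of order $m$. Therefore $z_k'\in I_m$ for $k>m$, which proves the first assertion. The coefficient of $x^{-m}$ gives $z_m'\equiv\Lambda'(u)z_m\Lambda(u)^{-1}$, that is,
\begin{equation}\label{eq:top-letter}
 z_m^*\equiv E\,z_m\,\Lambda(u)^{-1}D\pmod{I_m}\,.
\end{equation}
For $m=5$, this is \eqref{eq:mod-five}.

Now work modulo $I_4$. By \eqref{eq:two-three}, we have $z_2^*\equiv z_2$ and $z_3^*\equiv z_3$. Further, $\Lambda(u)\equiv D+z_4u^{-4}$ and $\Lambda'(u)\equiv D+z_4'u^{-4}$, so $E\equiv1+z_4^*D^{-1}u^{-4}$. For $m=4$, equation \eqref{eq:top-letter} becomes
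\[
 z_4^*\bigl(1+D^{-1}z_4u^{-4}\bigr)\equiv\bigl(1+z_4^*D^{-1}u^{-4}\bigr)z_4\,.
\]
Hence $z_4^*\equiv z_4$, and \eqref{eq:mod-four} follows.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

By Lemma~\ref{lem:quotient}, the monomials act on the quotient $\overline B=\FF\langle z_2,z_3,z_4,z_5\rangle$ of $B$. Every word of $\overline B$ has a unique expression $v_0z_5v_1\cdots z_5v_m$, where the $v_i$ are possibly empty words in $z_2,z_3,z_4$. Its \emph{shape} is the tuple $(|v_0|,\ldots,|v_m|)$ of their weights. We say that one shape is \emph{lower} than another if it is longer, or if it has the same length and is lexicographically smaller. This is a total order. For a shape $s$, let $s+k$ be the shape obtained by adding $k$ to its first entry.

A normal monomial has a unique expression $P=P_0\lambda_5P_1\cdots\lambda_5P_m$, in which each $P_i$ has the form $\lambda(v)T_{k_1}\cdots T_{k_r}$, with $v$ a word in $z_2,z_3$, with $r\geq0$ and with $k_1,\ldots,k_r\in W$. Put
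\begin{equation}\label{eq:hat}
 \widehat P_i=v\,(z_4h_{k_r-4})\cdots(z_4h_{k_1-4}),\qquad
 \widehat P=\widehat P_0z_5\widehat P_1\cdots z_5\widehat P_m\,.
\end{equation}
All words in $\widehat P$ have the same shape, which we call the shape of $P$.

\begin{lem}\label{lem:leading}
For every normal monomial $P$, the image of $P(1)-\widehat P$ in $\overline B$ is a sum of words whose shapes are lower than that of $P$.
\end{lem}

\begin{proof}
Write a word of shape $s$ as $v_0v$, where $v_0$ contains no $z_5$, and $v$ is empty or begins with $z_5$. We claim that, for $k\in W$,
\begin{equation}\label{eq:insert}
 T_k(v_0v)=v_0\,z_4h_{k-4}\,v+(\text{words of shape lower than }s+k)\,.
\end{equation}
By Lemma~\ref{lem:quotient}, the operator $T(u)$ does not decrease the number of letters $z_5$. We may discard all terms in which this number increases, since their shapes are longer. Put $E_0=1+\sum_{j\geq4}z_4h_{j-4}u^{-j}$. If $v$ is empty, what remains of $T(u)v_0$ is $v_0E_0$, and \eqref{eq:insert} follows. If $v=z_5\tilde v$, then \eqref{eq:mod-four} and \eqref{eq:mod-five} allow us to replace $T(u)(v_0v)$ by
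\[
 v_0E_0\,z_5\,\bigl(\Lambda(u)^{-1}D\,\tilde v^*E\bigr)\,.
\]
The expression in parentheses is $\tilde v+O(u^{-1})$. In the coefficient of $u^{-k}$, taking the whole power $u^{-k}$ from $E_0$ gives $v_0z_4h_{k-4}v$. In every other term, the part before the first $z_5$ has weight less than $|v_0|+k$. This proves \eqref{eq:insert}.

The operators $\lambda_2$ and $\lambda_3$ change the shape $s$ to $s+2$ and $s+3$, and $\lambda_5$ puts a zero in front of it. These changes, and $s\mapsto s+k$, preserve the order of shapes. The lemma follows by applying the symbols of $P$ to $1$ one at a time, from right to left.
\end{proof}

We call the word $z_{\kk}$ reduced if $\kk$ is reduced.

\begin{prop}\label{prop:detect}
Every nonzero element of $B$ which is a sum of elements $R_{\kk}(1)$ contains a reduced word.
\end{prop}

\begin{proof}
A word in $z_2,z_3,z_4,z_5$ is reduced exactly when, for each occurrence of $z_4$, the maximal string of letters $z_2,z_3$ following it has the form $z_2^a$ or $z_2^az_3$ with $a\geq0$. For $k\in W$, exactly one word of $h_{k-4}$ has this form. Hence, for every normal monomial $P$, the sum $\widehat P$ contains exactly one reduced word $\rho(P)$. We recover $P$ from any word of $\widehat P$ by cutting it at the letters $z_4$ and $z_5$, as in \eqref{eq:hat}. Thus $\rho$ is a weight-preserving bijection from normal monomials to reduced words.

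By Proposition~\ref{prop:normal}, the given element is $\sum_{P\in S}P(1)$ for a finite nonempty set $S$ of normal monomials. Choose $P\in S$ of highest shape. By Lemma~\ref{lem:leading}, for each $Q\in S$ the word $\rho(P)$ has the same coefficient in $Q(1)$ as in $\widehat Q$. This coefficient is $1$ for $Q=P$ and $0$ otherwise. Therefore $\rho(P)$ occurs in the sum.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let $\mathcal S_n\subset\mathcal Z_n$ be the $\ZZ_{(2)}$-span of the $\zeta_q(\bl)$ with $\bl$ reduced and $|\bl|\leq n$. We show $\mathcal S_n=\mathcal Z_n$ by induction on $n$, the case $n=0$ being clear. Suppose that $\mathcal S_{n-1}=\mathcal Z_{n-1}$ and $\mathcal S_n\neq\mathcal Z_n$. The $\ZZ_{(2)}$-module $\mathcal Z_n/\mathcal S_n$ is finitely generated. By Nakayama's lemma, there is a nonzero linear map $\ell\colon\mathcal Z_n\to\FF$ which vanishes on $\mathcal S_n$, and hence on $\mathcal Z_{n-1}$. The element
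\[
 \sum_{|\kk|=n}\ell(\zeta_q(\kk))\,z_{\kk}\in B
\]
is nonzero and contains no reduced word. By Theorem~\ref{thm:fixed}, it is a sum of elements $R_{\kk}(1)$. This contradicts Proposition~\ref{prop:detect}.

The function $\varphi_k$ is a polynomial in $y$ of degree exactly $k$ which vanishes at $0$ and $-1$. By \eqref{eq:lattice}, the families $\varphi_2,\ldots,\varphi_k$ and $f_2,\ldots,f_k$ have the same $\QQ$-span for every $k$. This gives the assertion about the $Z(\bl)$.
\end{proof}

For the corollary, put $q=e^{2\pi i\tau}$ and
\[
 g(\kk)=\sum_{n_1>\cdots>n_r>0}\prod_{i=1}^r\psi_{k_i}(q^{n_i}),\qquad
 \psi_k(t)=\frac1{(k-1)!}\sum_{d\geq1}d^{k-1}t^d\,.
\]
For $k\geq2$, the function $\psi_k$ is a monic polynomial of degree $k$ in $\QQ[y]$ which vanishes at $0$ and $-1$. Hence $g(\kk)\equiv\zeta_q(\kk)$ modulo $\Fil_{|\kk|-1}$, and the $g(\kk)$ define the same filtration as the $Z(\kk)$. We use the following known results.
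\begin{enumerate}[(a)]
\item The assignment $G(\kk)\mapsto g(\kk)$ defines an isomorphism $\mathcal E_n\to\Fil_n/\Fil_{n-1}$. The natural map from $\bigoplus_n\mathcal E_n\otimes_{\QQ}\CC$ to the holomorphic functions on the upper half-plane is injective \cite[Main Theorem~B]{BK}.
\item The difference $G(\kk)-(-2\pi i)^{|\kk|}g(\kk)$ is a real linear combination of the series $(-2\pi i)^{|\bl|}g(\bl)$, where $\bl$ runs over the indices with $|\bl|<|\kk|$. This is the Fourier expansion in \cite[Section~2]{BT}.
\end{enumerate}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Part (i) follows from the Main Theorem and (a). For (ii), the number of reduced indices of weight $n$ equals the number of normal monomials of weight $n$. The factors $P_i$ of a normal monomial have the generating series $1/A(X)$, where
\[
 A(X)=(1-X^2-X^3)\Bigl(1-X^4-\frac{X^6}{1-X}\Bigr)=1-X^2-X^3-X^4+\frac{X^9}{1-X}\,.
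\]
The normal monomials therefore have the generating series $1/(A(X)-X^5)$.

For (iii), let $V$ be the real span of all $G(\kk)$. It is an algebra, and $V\cap iV=0$ by (a). By (b) and induction on the weight, we have $g(\kk)\in i^{|\kk|}V$. Both $\varphi_k$ and $\psi_k$ are multiplied by $(-1)^k$ under $t\mapsto1/t$. Thus $\varphi_k$ is a rational combination of the $\psi_j$ with $j\equiv k\pmod 2$, and $Z(\kk)\in i^{|\kk|}V$. It follows that
\[
 \qmzv=(\qmzv\cap V)\oplus(\qmzv\cap iV)
\]
is the required grading. The last assertion follows by projecting the spanning set of the Main Theorem to the two summands.
\end{proof}

\end{document}
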